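\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\V{\mathcal{V}}
\def\M{\mathcal{M}}
\def\RR{\mathcal{R}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}}
\def\ep{\varepsilon}
\def\tn{\tilde\nu}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{From cold Coulomb matter to the compressible\\ Euler equations in a physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A star is modeled as a compressible fluid whose density vanishes on a moving surface. Near that surface the reasons for using a fluid model no longer apply, and von Neumann asked whether the layer in which they fail can change the motion of the bulk. In this paper, we derive the Euler and Euler--Poisson equations with $\gamma=5/3$, together with their physical vacuum boundary, from the Born--Oppenheimer dynamics of nuclei and electrons. The interaction is the exact Coulomb potential, and the electrons are in their exact many-body ground state. The limit holds as long as the fluid solution is classical, for cold initial states without symmetry, whenever the density is high and the body is large compared with the screening length. The error is uniform in the number of particles.
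\end{abstract}

\section{Introduction}

The density $\rho$ and velocity $u$ of a self-gravitating barotropic gas satisfy
\begin{equation}\label{EP}
\begin{split}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)&=-\rho\nabla\phi,\qquad \phi=-G\,\rho*|x|^{-1}.
\end{split}
\end{equation}
Here $x\in\R^3$ and $G\ge0$. The case $G=0$ is the compressible Euler system. For cold and highly compressed matter, as in a white dwarf of small mass \cite{Cha}, the internal energy, pressure and enthalpy are
\begin{equation}\label{eos}
e(\rho)=c_F\rho^{5/3},\qquad p(\rho)=\tfrac23e(\rho),\qquad h=e'(\rho),\qquad c_F=\tfrac3{10}(3\pi^2)^{2/3}.
\end{equation}
The gas fills a bounded region $\Omega(t)$. Its boundary is a \emph{physical vacuum} if $h$ vanishes there and its outward normal derivative satisfies
\begin{equation}\label{pv}
-\infty<\partial_nh<0 .
\end{equation}

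For $G=0$, local well-posedness of this free boundary problem was proved by Jang and Masmoudi \cite{JM} and by Coutand and Shkoller \cite{CS}. Later work treats gravity \cite{GL}, low regularity \cite{IT} and global expansion \cite{HJ}. The paper \cite{JM} ends with a question that this theory leaves untouched. In 1949 von Neumann \cite{vN} observed that hydrodynamics must fail in a layer next to a vacuum front. He warned that, as with viscous boundary layers, the failure might affect the flow everywhere. Cold matter certainly has such a layer: near the surface the electrons bind to the nuclei, and \eqref{eos} is false.

The purpose of this article is to show that, for cold matter, the layer does not affect the bulk. We start from quantum nuclei moving on the exact electronic ground state energy surface. This is the Born--Oppenheimer model on which ab initio molecular dynamics is based. We prove that the nuclei follow the solution of \eqref{EP}--\eqref{pv}. The equation of state, local charge neutrality, isotropy of the stress and the motion of the free boundary are all conclusions of the theorem. To our knowledge no derivation of \eqref{EP}--\eqref{eos} from a many-body Coulomb dynamics was known, even in the absence of vacuum.

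\subsection{Derivations of compressible Euler flows}

We recall the closest results. At positive temperature, Olla, Varadhan and Yau \cite{OVY} derive the Euler equations from particles subject to a weak noise. Nachtergaele and Yau \cite{NY} treat fermions under unproved ergodicity and cutoff assumptions. Deng, Hani and Ma \cite{DHM} pass from hard spheres to fluids through the Boltzmann equation. These works do not treat a vacuum boundary.

At zero temperature, Oelschl\"ager \cite{Oe} obtains the pressure $\rho^2$ from a suitably scaled smooth potential. The same pressure is derived for bosons by Chen, Shen, Wu and Zhang \cite{CSWZ} and by Chong, Shen and Zhang \cite{CSZ}, with a semiclassical parameter that tends to zero more slowly than any power of the particle number. For Coulomb particles of one sign, the modulated energy of Serfaty \cite{Se} leads to pressureless or incompressible fluids \cite{Se,GP,HKI}. Han-Kwan \cite{HK} obtains compressible flow as the quasineutral limit of a Vlasov equation for cold ions, where the equation of state of the electrons is part of the model. The mean-field limit of fermions gives the Vlasov equation \cite{NS}, which is not a fluid equation.

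\subsection{Static theories of cold matter}

Much more is known about equilibrium. Lieb and Simon \cite{LSi} justified Thomas--Fermi theory for atoms and molecules. Hertel, Narnhofer and Thirring \cite{HNT} treated gravitating charged fermions in a mean-field scaling. Lieb and Yau \cite{LY87} derived Chandrasekhar's theory of stellar equilibrium from quantum mechanics, in a model that takes local neutrality for granted. Our theorem is a time-dependent, nonrelativistic counterpart of that result in which the electrostatic forces are kept. It relies on inequalities from the theory of the stability of matter \cite{LS}.

In the next section we introduce the model and state the theorem.

\section{Microscopic Formulation and Main Result}

\subsection{Derivation of the scaled system}

Consider $n$ nuclei of charge $Z\in\mathbb N$ and mass $M\ge1$ at $R=(R_1,\dots,R_n)$, and $N=Zn$ electrons of spin $\frac12$ at $x_1,\dots,x_N$. Let $y_a$ and $e_a\in\{Z,-1\}$ be the positions and charges of all these particles, and put
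\[
g(x)=|x|^{-1},\qquad V=\sum_{a<b}e_ae_b\,g(y_a-y_b).
\]
In atomic units, with gravitational constant $G_0\ge0$, the Born--Oppenheimer Hamiltonian is
\[
-\frac1{2M}\sum_k\Delta_{R_k}+\inf\operatorname{spec}\Big(-\frac12\sum_j\Delta_{x_j}+V\Big)-G_0M^2\sum_{k<l}g(R_k-R_l).
\]
The infimum is over antisymmetric electronic states, at fixed $R$. For a body of size $L$ we set
\[
\hbar=N^{-1/3},\quad \kappa=\hbar L,\quad \lambda=\hbar\kappa^{-1/2},\quad \ep=\hbar(MZ)^{-1/2},\quad G=G_0M^2LN^{1/3}Z^{-2}.
\]Thus $\kappa$ is the distance between electrons in Bohr radii, and $\lambda$ is the screening length divided by $L$. We measure lengths in units of $L$, multiply the Hamiltonian by $\kappa^2/Z$ and rescale time. The wave function $\Psi(t,R)$ of the nuclei then solves
\begin{equation}\label{BO}
i\ep\partial_t\Psi=H\Psi,\qquad H=-\frac{\ep^2}2\sum_k\Delta_{R_k}+n\V(R),
\end{equation}
where
\begin{equation}\label{E}
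\begin{split}
\V(R)&=E(R)-\frac G{n^2}\sum_{k<l}g(R_k-R_l),\\
E(R)&=\inf\operatorname{spec}\,\mathsf H(R),\qquad \mathsf H(R)=\frac1N\Big(-\frac{\hbar^2}2\sum_j\Delta_{x_j}+\kappa\hbar V\Big).
\end{split}
\end{equation}
For fixed $N$, Hardy's inequality shows that $E$ is the sum of the nuclear repulsion and a bounded Lipschitz function of $R$. Hence $H$ is self-adjoint on $H^2(\R^{3n})$, and \eqref{BO} is globally well posed in $H^1$. We impose no symmetry on $\Psi$, so both statistics of the nuclei are included.

\subsection{Classical solutions in a physical vacuum}

We call $(\rho,u)$ a \emph{classical solution} on $[0,T]$ if there are $h,u\in C^2([0,T]\times\R^3)$, with $h=-1$ and $u=0$ outside a fixed ball, such that
\[
\rho=\frac{(2h_+)^{3/2}}{3\pi^2},\qquad \int\rho\,dx=1,\qquad \nabla h\neq0\ \text{ on }\{h=0\},
\]
and \eqref{EP} holds in $\Omega(t)=\{h(t,\cdot)>0\}$. Here $h_\pm=\max(\pm h,0)$. Outside $\Omega(t)$ the functions $h,u$ are only extensions and solve no equation. Such extensions exist whenever the enthalpy and velocity are $C^2$ up to an embedded boundary satisfying \eqref{pv}. For $G=0$ and smooth data, \cite{JM} provides a classical solution for a short time, if one uses sufficiently many derivatives. For $G>0$, the Lane--Emden star of index $3/2$ is an example for every $T$.

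We have $\rho\in C^1$ and $h_-\ge c\min\{1,\dist(x,\Omega(t))\}$. The residuals
\[
r_1=\partial_th+u\cdot\nabla h+\tfrac23h\dv u,\qquad r_2=\partial_tu+u\cdot\nabla u+\nabla(h+\phi)
\]
are bounded, are Lipschitz in $x$, and vanish in $\Omega(t)$. Therefore
\begin{equation}\label{res}
|r_1|+|r_2|\le Ch_-\quad\text{on }[0,T]\times\R^3 .
\end{equation}

\subsection{Notation}

The empirical measure of the nuclei is $\nu=\frac1n\sum_k\delta_{R_k}$. For a function $F$ of $R$ we write $\langle F\rangle_t=\int F|\Psi(t)|^2dR$. The momentum density $j(t)$ is defined by
\[
\int w\cdot j\,dx=\frac1n\sum_k\int w(R_k)\cdot J_k\,dR,\qquad J_k=\ep\operatorname{Im}(\bar\Psi\nabla_k\Psi).
\]
Let $\|w\|_{\Lip}=\sup|w|+\Lip(w)$, and let $\|\cdot\|_*$ be the dual norm on measures. We write
\[
D(f)=\frac12\iint g(x-y)f(x)f(y)\,dxdy=\frac1{8\pi}\|\nabla g*f\|_2^2 .
\]
Thus $D^{1/2}$ is a multiple of the $\dot H^{-1}$ norm. We fix a smooth radial probability density $\chi$ supported in the unit ball, and put $\chi_r=r^{-3}\chi(\cdot/r)$. Finally,
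\[
\eta=\kappa^{1/8}+\lambda,\qquad\theta=\kappa^{1/4},\qquad\ell=\theta\lambda=\hbar/\theta .
\]
For $\eta\le1$ we have $\ep\le\hbar\le\ell\le\lambda\le\eta$. We will often use $\kappa\hbar N=\lambda^{-2}$ and $N\ell^3=\theta^{-3}$. Constants may depend on $Z,G,T,h,u$, but never on $N,L,M,R$ or $\Psi$.

\subsection{Energy and main result}

We measure the preparation of a normalized initial state $\Psi_0\in H^1$ by
\begin{equation}\label{delta}
\delta=\Big(\frac1n\langle\Psi_0,H\Psi_0\rangle-\mathfrak E\Big)_++\big\langle\|\nu-\rho(0)\|_*\big\rangle_0+\|j(0)-\rho u(0)\|_* ,
\end{equation}
where $\mathfrak E=\int(\frac12\rho|u|^2+e(\rho)+\frac12\rho\phi)\,dx$ at $t=0$. So $\delta$ is small when $\Psi_0$ has the density and momentum of the fluid, and no more energy.

\begin{theorem}\label{main}
Fix $Z$, $G\ge0$ and a classical solution $(\rho,u)$ on $[0,T]$. There are $\eta_0,C>0$ with the following property. If $\eta\le\eta_0$ and $\delta\le1$, then for all $t\in[0,T]$ the solution of \eqref{BO} satisfies
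\begin{align}
\big\langle\|\nu-\rho(t)\|_*\big\rangle_t+\|j(t)-\rho u(t)\|_*&\le C(\delta+\eta)^{1/2},\label{m1}\\
\frac1n\sum_k\big\|(-i\ep\nabla_k-u(t,R_k))\Psi(t)\big\|_2^2&\le C(\delta+\eta),\label{m2}\\
\Big\langle\int\min\{1,\dist(x,\Omega(t))\}\,d\nu\Big\rangle_t&\le C(\delta+\eta).\label{m3}
\end{align}
Moreover, whenever $\eta\le\eta_0$ there exist symmetric and antisymmetric initial states with $\delta\le C(\eta+M^{-1})$.
\end{theorem}

Estimate \eqref{m1} is a law of large numbers for the positions of the nuclei. Estimate \eqref{m2} says that the nuclei stay cold, and \eqref{m3} says that all but a small fraction of them stay close to the fluid domain. Since $\kappa=LN^{-1/3}$ and $\lambda^{-2}=LN^{1/3}$, the condition $\eta\to0$ means exactly that
\[
N^{-1/3}\ll L\ll N^{1/3}.
\]
No relation between $\kappa$ and $\lambda$ is required. In particular one may let $N\to\infty$ first, at a fixed high density. This is the relevant order for a white dwarf, where $\lambda\sim10^{-18}$ and $\kappa\sim10^{-2}$.

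The proof uses a modulated energy, in the tradition of \cite{Da,Br,Se}. For a small constant $\sigma$, to be fixed later, put
\begin{equation}\label{W}
\begin{split}
Y(t,R)&=D\big(\chi_\sigma*(\nu-\rho)\big),\\
W(t,R)&=\V(R)-\int(h+\phi)\,d\nu+\int\big(p(\rho)+\tfrac12\rho\phi\big)dx+(G+1)Y,\\
\M(t)&=\frac1{2n}\sum_k\|P_k\|_2^2+\langle W\rangle_t,\qquad P_k=(-i\ep\nabla_k-u(t,R_k))\Psi .
\end{split}
\end{equation}
The negative values of $h$ penalize nuclei in the vacuum region, as in the energy--Casimir functionals for steady stars \cite{Re}. The term $Y$ compensates for the sign of the gravitational energy.

The derivative of $\M$ contains the stress of the electrons, and this is the main difficulty. A Fermi sphere deformed by an amount $s$ has excess energy of order $s^2$ but shear stress of order $s$. Closeness in energy to the fluid state is therefore too weak for Gronwall's inequality. The key point is that the electronic ground state is locally a spherical Fermi sea for \emph{every} configuration of the nuclei, including those far from the fluid state. Since the nuclei may form arbitrarily dense clumps, we prove this on a partition adapted to the electron density. Partitions of this kind have been used to prove Lieb--Thirring inequalities \cite{Nam}, and the comparison within each cube is the bracketing argument of \cite{LSi}.

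Section \ref{s3} collects the estimates on Coulomb systems. Section \ref{s4} contains the a priori estimates, which are pointwise in $R$. Theorem \ref{main} is proved in Section \ref{s5}, and Section \ref{s6} discusses its scope.

\section{Coulomb systems}\label{s3}

From now on the $R_k$ are distinct. We set
\[
d(x)=\min_k|x-R_k|,\qquad D_k=\tfrac12\min_{l\ne k}|R_k-R_l|.
\]

\subsection{Known inequalities}

A density matrix is an operator $\gamma=\sum_iq_i|v_i\rangle\langle v_i|$ on $L^2(\R^3;\mathbb C^2)$, with $v_i$ orthonormal, $0\le q_i\le1$ and $\sum q_i=N$. Its density, kinetic energy tensor and kinetic energy are
\[
\rho_\gamma=\frac1N\sum_iq_i|v_i|^2,\qquad
(\tau_\gamma)_{\alpha\beta}=\frac{\hbar^2}{2N}\sum_iq_i\operatorname{Re}(\partial_\alpha\bar v_i\cdot\partial_\beta v_i),\qquad
\K_\gamma=\int\tr\tau_\gamma .
\]
The Hartree energy of a probability density $f$ is
\[
\HH(f)=\lambda^{-2}\Big(D(f)-\int g*f\,d\nu+n^{-2}\sum_{k<l}g(R_k-R_l)\Big).
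\]
We use five published results.

\begin{itemize}
\item[(K1)] (Lieb--Thirring \cite{LT}.) $\int\rho_\gamma^{5/3}\le C\K_\gamma$.
\item[(K2)] (Lieb--Oxford \cite{LO}.) If $\gamma$ is the one-particle density matrix of a normalized antisymmetric $\Phi\in H^1$, then $\frac{\kappa\hbar}N\langle\Phi,V\Phi\rangle\ge\HH(\rho_\gamma)-C\kappa\int\rho_\gamma^{4/3}$.
\item[(K3)] (Lieb \cite{Li}.) $E(R)\le\K_\gamma+\HH(\rho_\gamma)$ for every density matrix with $\K_\gamma<\infty$.
\item[(K4)] (Baxter, Lieb--Yau; \cite[Theorem 5.4]{LS}.) For any numbers of electrons and nuclei and any real $Z>0$,
\[
V\ge-(2Z+1)\sum_j\frac1{d(x_j)}+\frac{Z^2}8\sum_k\frac1{D_k}.
\]
\item[(K5)] (Zhislin \cite{Zh}.) The neutral system $\mathsf H(R)$ has a ground state.
\end{itemize}

\subsection{The Coulomb virial}

For a Lipschitz vector field $w$, define the symmetric bilinear form
\[
B^w(f,f')=\frac12\iint(w(x)-w(y))\cdot\nabla g(x-y)f(x)f'(y)\,dxdy .
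\]
The next lemma is a version, for charges of both signs, of the commutator estimate in \cite{Se}.

\begin{lemma}\label{vir}
For bounded $f$ with compact support, $|B^w(f,f)|\le C\Lip(w)D(f)$. Suppose that the balls $B(y_a,2r_a)$ are disjoint and $f=\sum_ae_a\chi_{r_a}(\cdot-y_a)$, with real $e_a$. Then
\begin{equation}\label{newton}
D(f)=\sum_{a<b}e_ae_b\,g(y_a-y_b)+D(\chi)\sum_a\frac{e_a^2}{r_a}.
\end{equation}
Moreover there is a field $\tilde w$ with $\Lip(\tilde w)\le C\Lip(w)$ and $|\tilde w-w|\le2\Lip(w)\max_ar_a$ such that
\begin{equation}\label{rigid}
\sum_{a<b}e_ae_b\,(w(y_a)-w(y_b))\cdot\nabla g(y_a-y_b)=B^{\tilde w}(f,f).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=g*f$. Since $-\Delta\psi=4\pi f$, an integration by parts gives
\[
B^w(f,f)=\int f\,w\cdot\nabla\psi=\frac1{4\pi}\int\nabla w:\big(\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2I\big).
\]
This proves the first claim. Identity \eqref{newton} is Newton's theorem. Take a cutoff $0\le\zeta\le1$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and put
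\[
\tilde w(x)=w(x)+\sum_a\zeta\Big(\frac{x-y_a}{r_a}\Big)\big(w(y_a)-w(x)\big).
\]
This field has the stated bounds and equals $w(y_a)$ on $B(y_a,r_a)$. So the diagonal terms in $B^{\tilde w}(f,f)$ vanish. The other terms are computed by the mean value property of $\nabla g$.
\end{proof}

\begin{lemma}\label{Vplus}
Let $V^+=V+(2Z+2)\sum_j1/d(x_j)$. If all the $y_a$ are distinct, then $\sum_k1/D_k\le CV^+$ and
\[
\Big|\sum_{a<b}e_ae_b\,(w(y_a)-w(y_b))\cdot\nabla g(y_a-y_b)\Big|\le C\Lip(w)V^+ .
\]
\end{lemma}

\begin{proof}
By (K4), $\sum_j1/d(x_j)+\sum_k1/D_k\le CV^+$. Let $d_k$ be the distance from $R_k$ to the nearest electron. If $d_k<D_k$, then $R_k$ is the unique nucleus nearest to that electron. Hence
\[
\sum_k\frac1{d_k}\le\sum_k\frac1{D_k}+\sum_j\frac1{d(x_j)}\le CV^+ .
\]
Now apply (K4) to $V/Z^2$, exchanging the two species and replacing $Z$ by $1/Z$. This gives
\[
\sum_j\frac1{\min_{i\ne j}|x_i-x_j|}\le C\Big(V+C\sum_k\frac1{d_k}\Big)\le CV^+ .
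\]
So the radii $r_a=\frac14\min_{b\ne a}|y_a-y_b|$ satisfy $\sum_a1/r_a\le CV^+$. With these radii, \eqref{newton} gives $D(f)\le CV^+$, and Lemma \ref{vir} concludes the proof.
\end{proof}

\subsection{Smeared nuclei}

Put
\[
s_k=\min\{\hbar,D_k/2\},\qquad\tn=\frac1n\sum_k\chi_{s_k}(\cdot-R_k),\qquad A=\frac{D(\chi)}{\lambda^2n^2}\sum_k\frac1{s_k}.
\]
We have $\int_{\{d<\hbar\}}d^{-5/2}\le Cn\hbar^{1/2}\le C\hbar^{-5/2}$. By H\"older's inequality, every probability density $f$ satisfies
\begin{equation}\label{att}
\hbar\int\frac fd\le1+C\|f\|_{5/3}.
\end{equation}
Newton's theorem gives $0\le g*\nu-g*\tn\le1/(nd)$. Since $\lambda^{-2}/n=Z\kappa\hbar$, it follows from \eqref{newton} and \eqref{att} that
\begin{equation}\label{har}
\big|\HH(f)-\lambda^{-2}D(f-\tn)+A\big|\le C\kappa(1+\|f\|_{5/3}).
\end{equation}

\subsection{Fermions in a cube}

Suppose that $\R^3$ is partitioned into cubes $Q$, and that $\int_Qf=0$ for each of them. The inequality $\|w-w_Q\|_{L^6(Q)}\le C\|\nabla w\|_{L^2(Q)}$, where $w_Q$ is the mean of $w$, is scale invariant. By duality it gives
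\begin{equation}\label{poin}
D(f)\le C\sum_Q\|f\|_{L^{6/5}(Q)}^2 .
\end{equation}

\begin{lemma}\label{weyl}
Let $Q$ be a cube of side $\ell_Q$, let $0\le m_Q\le C_*\ell^3$, and put
\[
a_Q=c_Fm_Q^{5/3}\ell_Q^{-2},\qquad b_Q=\theta\,m_Q(\ell/\ell_Q)^2 .
\]
There is a constant $C_1$, depending only on $C_*$, such that the following hold.

\emph{(i)} If $\int_Q\rho_\gamma=m_Q$, $\omega$ is a unit vector parallel to an edge of $Q$, and $|s|\le\frac12$, then
\[
\int_Q(\tr\tau_\gamma+s\,\omega\cdot\tau_\gamma\omega)\ge(1+s)^{1/3}a_Q-C_1b_Q .
\]

\emph{(ii)} There is an operator $0\le\gamma_Q\le1$ of trace $Nm_Q$, built from Dirichlet eigenfunctions of $Q$, with $\K_{\gamma_Q}\le a_Q+C_1b_Q$ and $\rho_{\gamma_Q}\le8m_Q/|Q|$.
\end{lemma}

\begin{proof}
Consider $-\Delta-s\partial_\omega^2$ on $L^2(Q;\mathbb C^2)$, with Neumann or Dirichlet conditions. By counting lattice points in an ellipsoid, its $i$-th eigenvalue is
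\[
\ell_Q^{-2}\big((1+s)^{1/3}(3\pi^2i)^{2/3}+O(i^{1/3})\big).
\]
Fill the lowest levels with $k=Nm_Q$ particles, allowing a fractional occupation of the last one. The energy is
\[
\ell_Q^{-2}\big(2c_F(1+s)^{1/3}k^{5/3}+O(k^{4/3}+k)\big).
\]
Since $k\le C_*\theta^{-3}$, multiplication by $\hbar^2/2N$ turns this into $(1+s)^{1/3}a_Q+O(b_Q)$. For (i), the operator $1_Q\gamma1_Q$ lies between $0$ and $1$ and has trace $k$, so its Neumann energy is at least that of the lowest levels. For (ii), take $s=0$ and use products of sines, whose squares are at most $8/|Q|$.
\end{proof}

\section{A Priori Energy Estimates}\label{s4}

We write
\[
\Lambda=2+E(R),\qquad\D=\partial_t+\sum_ku(t,R_k)\cdot\nabla_k .
\]
The goal of this section is the following proposition.

\begin{proposition}\label{prop}
There are $\sigma,\eta_0,C_0,C>0$ such that, for $\eta\le\eta_0$, the function $W^+=W+C_0\eta\Lambda$ satisfies
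\begin{gather}
1\le\Lambda\le2\V+C,\label{p1}\\
D(\tn-\rho)+Y+\int h_-\,d\nu\le CW^+,\label{p2}\\
|\D W|\le CW^+,\label{p3}
\end{gather}
for all $t\in[0,T]$ and almost every $R$.
\end{proposition}

It rests on two lemmas about the electrons. Fix $R$ and a normalized ground state $\Phi$ of $\mathsf H(R)$. Let $\rho_e$, $\tau$ and $\K$ be the density, kinetic energy tensor and kinetic energy of its density matrix. Put
\[
\C=\frac{\kappa\hbar}N\langle\Phi,V^+\Phi\rangle\ge0 .
\]

\begin{lemma}\label{L1}
If $\eta$ is small, then $\Lambda\ge1$ and $1+\K+\C\le2\Lambda$. There is a probability density $\rho_\sharp$ with $\int\rho_\sharp^{5/3}\le C\Lambda$ such that
\begin{gather}
\Big|E-\int e(\rho_\sharp)-\C\Big|\le C\eta\Lambda,\label{a}\\
D(\rho_\sharp-\tn)+n^{-2}\sum_ks_k^{-1}\le C\lambda^2\Lambda,\label{b}\\
\Big|\int S:\big(2\tau-p(\rho_\sharp)I\big)\Big|\le C\eta\Lambda\|S\|_{\Lip}\quad\text{for every matrix field }S.\label{c}
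\end{gather}
\end{lemma}

\begin{lemma}\label{L2}
If $\eta$ is small and $E$ is differentiable at $R$, then every vector field $w\in C_c^2(\R^3)$ satisfies
\[
\Big|\sum_kw(R_k)\cdot\nabla_kE+\int p(\rho_\sharp)\dv w\Big|\le C\|w\|_{C^2}(\C+\eta\Lambda).
\]
\end{lemma}

The objects $\Phi$, $\C$ and $\rho_\sharp$ do not appear in Proposition \ref{prop}. We therefore need no measurability in $R$ for them.

\subsection{The proof of Lemma \ref{L1}: the local Fermi sea}

\emph{Step 1. Neutrality.} By \eqref{att} and (K1),
\begin{equation}\label{KC}
0\le\K+\C-E=(2Z+2)\kappa\hbar\int\frac{\rho_e}d\le C\kappa(1+\K).
\end{equation}
For small $\kappa$ this gives $\Lambda\ge1$ and $1+\K+\C\le2\Lambda$. In particular $\int\rho_e^{5/3}\le C\Lambda$. Lemma \ref{Vplus} gives $A\le C(\kappa+\C)\le C\Lambda$, which is the second part of \eqref{b}. By (K2) and \eqref{har},
\begin{equation}\label{low}
E\ge\K+\lambda^{-2}D(\rho_e-\tn)-A-C\kappa\Lambda .
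\end{equation}
Consequently
\begin{equation}\label{neut}
D(\rho_e-\tn)\le C\lambda^2\Lambda .
\end{equation}

\emph{Step 2. The partition.} Fix a unit vector $\omega$, and start from a grid of cubes of side $\ell$ with one edge parallel to $\omega$. Whenever a cube has $\int_Q\rho_e>\ell^3$, divide it into eight equal cubes. Since $\rho_e\in L^1$, this stops after finitely many steps. We obtain a partition into cubes of sides $\ell_Q\le\ell$ and masses $m_Q=\int_Q\rho_e\le\ell^3$. Put
\[
\rho_\sharp=\sum_Q\frac{m_Q}{|Q|}1_Q .
\]
Then $a_Q=\int_Qe(\rho_\sharp)$, and $\sum a_Q\le\int e(\rho_e)\le C\Lambda$ by Jensen's inequality.

If $\ell_Q<\ell$, the parent of $Q$ has mass larger than $\ell^3$. Hence $(\ell/\ell_Q)^3\le C\rho_e^*$ on $Q$, where $\rho_e^*$ is the Hardy--Littlewood maximal function. The maximal inequality in $L^{5/3}$ gives
\begin{equation}\label{bQ}
\sum_Qb_Q\le\theta\Big(1+C\int\rho_e\,(\rho_e^*)^{2/3}\Big)\le C\theta\Lambda .
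\end{equation}

Let $f$ be any function with $0\le f\le8\rho_\sharp$ and $\int_Qf=m_Q$ for all $Q$. By \eqref{poin}, interpolation between $L^1$ and $L^{5/3}$, and $m_Q^{2/3}\le\ell^2$,
\begin{equation}\label{close}
D(f-\rho_e)\le C\sum_Qm_Q^{7/6}\Big(\int_Q\rho_e^{5/3}\Big)^{1/2}\le C\ell^2\Big(\int\rho_e^{5/3}\Big)^{1/2}\le C\theta^2\lambda^2\Lambda .
\end{equation}
Taking $f=\rho_\sharp$ and using \eqref{neut} completes the proof of \eqref{b}.

\emph{Step 3. Comparison with a trial state.} Let $\gamma'=\bigoplus_Q\gamma_Q$, with $\gamma_Q$ from Lemma \ref{weyl}(ii), and let $f=\rho_{\gamma'}$. By (K3), \eqref{har} and \eqref{bQ},
\[
E\le\sum_Qa_Q+\lambda^{-2}D(f-\tn)-A+C\theta\Lambda .
\]
By \eqref{neut} and \eqref{close},
\[
D(f-\tn)-D(\rho_e-\tn)\le D(f-\rho_e)+2\sqrt{D(f-\rho_e)D(\rho_e-\tn)}\le C\theta\lambda^2\Lambda .
\]
We now subtract \eqref{low}. The term $A$, which need not be small, cancels, and we are left with
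\[
\K\le\sum_Qa_Q+C\theta\Lambda .
\]
Define $x_Q=\int_Q\tr\tau-a_Q+C_1b_Q$. Lemma \ref{weyl}(i) with $s=0$ shows that $x_Q\ge0$. Therefore
\begin{equation}\label{xQ}
\sum_Qx_Q\le C\theta\Lambda,\qquad\sum_Q\Big|\int_Q\tr\tau-a_Q\Big|\le C\theta\Lambda .
\end{equation}
Together with \eqref{KC}, this proves \eqref{a}.

\emph{Step 4. Isotropy.} Lemma \ref{weyl}(i) gives
\[
s\int_Q\omega\cdot\tau\omega\ge\Big(\frac s3-Cs^2\Big)a_Q-x_Q,\qquad|s|\le\tfrac12 .
\]
Take $s=\pm\theta^{1/2}$ and sum over $Q$. By \eqref{xQ},
\[
\sum_Q\Big|\int_Q\omega\cdot\tau\omega-\frac{a_Q}3\Big|\le C\theta^{1/2}\Lambda .
\]
A scalar function $w$ varies by at most $C\ell\Lip(w)$ on each cube, and $0\le\omega\cdot\tau\omega\le\tr\tau$. Since $\theta^{1/2}+\ell\le\eta$, we obtain
\begin{equation}\label{iso}
\Big|\int w\big(\omega\cdot\tau\omega-\tfrac13\tr\tau\big)\Big|+\Big|\int w\big(\tr\tau-e(\rho_\sharp)\big)\Big|\le C\eta\Lambda\|w\|_{\Lip}.
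\end{equation}
The first term does not involve the partition, so its bound holds for every $\omega$. Using the coordinate directions and their bisectors, we conclude that
\[
\Big|\int S:\big(\tau-\tfrac13(\tr\tau)I\big)\Big|\le C\eta\Lambda\|S\|_{\Lip}.
\]
Fix one partition to define $\rho_\sharp$. The second term of \eqref{iso} and the relation $p=\frac23e$ now give \eqref{c}. \qed

\subsection{The proof of Lemma \ref{L2}: the pressure}

Let $X_s$ be the flow of $w$. We move the electrons along with the nuclei, by setting
\[
\Phi_s(X_sx_1,\dots,X_sx_N)\prod_j\det DX_s(x_j)^{1/2}=\Phi(x_1,\dots,x_N).
\]
The state $\Phi_s$ is normalized and antisymmetric. Hence $\langle\Phi_s,\mathsf H(X_sR)\Phi_s\rangle\ge E(X_sR)$, with equality at $s=0$. Both sides are differentiable at $s=0$, so their derivatives agree. Changing variables and differentiating, we find
\[
\begin{split}
\sum_kw(R_k)\cdot\nabla_kE={}&-2\int\nabla w:\tau-\frac{\hbar^2}4\int\nabla\dv w\cdot\nabla\rho_e\\
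&+\frac{\kappa\hbar}N\Big\langle\Phi,\sum_{a<b}e_ae_b\,(w(y_a)-w(y_b))\cdot\nabla g(y_a-y_b)\,\Phi\Big\rangle .
\end{split}
\]
Differentiation under the integral is allowed in the Coulomb term because its difference quotients are bounded by a multiple of $\sum_{a<b}g(y_a-y_b)$.

By \eqref{c}, the first term equals $-\int p(\rho_\sharp)\dv w$ up to an error $C\eta\Lambda\|w\|_{C^2}$. The second is at most $C\hbar\K^{1/2}\|w\|_{C^2}$, since $\hbar\|\nabla\rho_e\|_1\le C\K^{1/2}$. The third is at most $C\Lip(w)\,\C$ by Lemma \ref{Vplus}. \qed

\subsection{The proof of Proposition \ref{prop}}

\emph{Step 1. Passing from nuclei to electrons.} By the Hardy--Littlewood--Sobolev inequality, $D(\rho_\sharp)\le C\|\rho_\sharp\|_{6/5}^2\le C\Lambda^{1/2}$. By \eqref{newton} and \eqref{b},
\begin{equation}\label{Dnu}
n^{-2}\sum_{k<l}g(R_k-R_l)\le D(\tn)\le C(\Lambda^{1/2}+\lambda^2\Lambda).
\end{equation}
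For small $\lambda$ this proves \eqref{p1}.

Let $w$ be Lipschitz and constant outside a fixed ball. Since $s_k\le\hbar$, estimate \eqref{b} gives
\begin{equation}\label{tr}
\Big|\int w\,d\nu-\int w\rho_\sharp\Big|\le C\Lip(w)(\hbar+\lambda\Lambda^{1/2})\le C\Lip(w)\,\eta\Lambda .
\end{equation}
Put $\mu=\rho_\sharp-\rho$. We have $D(\mu)\le C\Lambda$ and $D(\chi_\sigma*(\nu-\tn))\le C_\sigma\hbar^2$. Also, convolution with $\chi_\sigma$ does not increase $D$. Thus \eqref{b} implies
\begin{equation}\label{DY}
D(\tn-\rho)=D(\mu)+O(\eta\Lambda),\qquad Y=D(\chi_\sigma*\mu)+O(\eta\Lambda),
\end{equation}
where the second error depends on $\sigma$.

\emph{Step 2. Coercivity.} We split $W=F-G\G+(G+1)Y$, where
\[
F=E-\int h\,d\nu+\int p(\rho),\qquad\G=n^{-2}\sum_{k<l}g(R_k-R_l)-\int g*\rho\,d\nu+D(\rho).
\]
Define the relative internal energy
\[
\RR=\int\big(e(\rho_\sharp)-h\rho_\sharp+p(\rho)\big)=\int\big(e(\rho_\sharp)-e(\rho)-e'(\rho)\mu\big)+\int h_-\rho_\sharp .
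\]
Both integrands on the right are nonnegative. By \eqref{a} and \eqref{tr},
\begin{equation}\label{FR}
F=\RR+\C+O(\eta\Lambda),\qquad\int h_-\,d\nu\le\RR+C\eta\Lambda .
\end{equation}
Since $g*\rho$ is Lipschitz, \eqref{newton}, \eqref{b} and \eqref{DY} give $\G=D(\mu)+O(\eta\Lambda)$.

We claim that, with $C$ independent of $\sigma\le1$,
\begin{equation}\label{short}
D(\mu)-D(\chi_\sigma*\mu)\le C\sigma^{1/5}\RR .
\end{equation}
The left side is the quadratic form with kernel $\frac12k_\sigma$, where $k_\sigma=g-\chi_\sigma*\chi_\sigma*g$. This form is nonnegative because $|\hat\chi|\le1$. By Newton's theorem, $0\le k_\sigma\le g1_{\{|x|\le2\sigma\}}$. Hence $\|k_\sigma\|_1\le C\sigma^2$ and $\|k_\sigma\|_{5/2}\le C\sigma^{1/5}$.

Write $\mu=\mu_1+\mu_2$, where $\mu_2$ is the restriction of $\mu$ to $\{\rho_\sharp>2\sup\rho+1\}$. The convexity of $e$ gives
\[
\|\mu_1\|_2^2+\|\mu_2\|_1+\|\mu_2\|_{5/3}^{5/3}\le C\RR .
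\]
Since also $\|\mu_2\|_1\le1$, we have $\|\mu_2\|_1\le C\RR^{2/5}$. The left side of \eqref{short} is therefore at most
\[
\|k_\sigma\|_1\|\mu_1\|_2^2+\|k_\sigma\|_{5/2}\|\mu_2\|_1\|\mu_2\|_{5/3}\le C\sigma^{1/5}\RR ,
\]
as claimed.

Now fix $\sigma$ so that $(G+1)C\sigma^{1/5}\le\frac12$. Combining the estimates above,
\[
W=\RR+\C+D(\mu)-(G+1)\big(D(\mu)-D(\chi_\sigma*\mu)\big)+O(\eta\Lambda).
\]
For $C_0$ large we obtain
\begin{equation}\label{coer}
W^+\ge\tfrac12\RR+\C+D(\mu)+\eta\Lambda .
\end{equation}
With \eqref{DY} and \eqref{FR}, this proves \eqref{p2}.

\emph{Step 3. The derivative of $F$.} Assume that $E$ is differentiable at $R$, which is true almost everywhere. The continuity equation gives $\frac d{dt}\int p(\rho)=-\frac23\int p(\rho)\dv u$. Hence
\[
\D F=\sum_ku(R_k)\cdot\nabla_kE+\frac23\int h\dv u\,d\nu-\int r_1\,d\nu-\frac23\int p(\rho)\dv u .
\]
We apply Lemma \ref{L2} to the first term, \eqref{tr} to the second, and \eqref{res} and \eqref{FR} to the third. The result is
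\[
\D F=-\frac23\int\big(e(\rho_\sharp)-h\rho_\sharp+p(\rho)\big)\dv u+O(\RR+\C+\eta\Lambda).
\]
The expression in parentheses is nonnegative and has integral $\RR$. So $|\D F|\le CW^+$ by \eqref{coer}.

\emph{Step 4. The derivatives of $\G$ and $Y$.} Let $\tilde u$ be the field given by Lemma \ref{vir} for the points $R_k$ and radii $s_k$. The continuity equation and \eqref{rigid} give
\[
\D\G=B^{\tilde u}(\tn,\tn)-2B^u(\nu,\rho)+B^u(\rho,\rho).
\]
Here $2B^u(\nu,\rho)$ is the integral against $\nu$ of the Lipschitz function $u\cdot\nabla g*\rho-g*\dv(\rho u)$. We may thus replace $\nu$ by $\tn$ at a cost $O(\hbar)$.

For a probability density $f$ and a bounded field $w$,
\[
|2B^w(f,\rho)|=\Big|\int f\,w\cdot\nabla g*\rho+\int\rho\,w\cdot\nabla g*f\Big|\le C\|w\|_\infty\big(1+D(f)^{1/2}\big).
\]
Since $|\tilde u-u|\le C\hbar$, by \eqref{Dnu} we may also replace $u$ by $\tilde u$ at a cost $O(\hbar\Lambda)$. Therefore
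\[
|\D\G|\le|B^{\tilde u}(\tn-\rho,\tn-\rho)|+C\hbar\Lambda\le CD(\tn-\rho)+C\eta\Lambda\le CW^+ .
\]

Finally, let $\psi=\chi_\sigma*\chi_\sigma*g*(\nu-\rho)$. The Cauchy--Schwarz inequality and direct differentiation give
\begin{equation}\label{psi}
\|\nabla\psi\|_{\Lip}\le CY^{1/2},\qquad n\nabla_kY=\nabla\psi(R_k),\qquad\D Y=\int u\cdot\nabla\psi\,d(\nu-\rho).
\end{equation}
The function $u\cdot\nabla\psi$ is Lipschitz and supported in a fixed ball. Hence
\[
|\D Y|\le CY^{1/2}\big(D(\tn-\rho)^{1/2}+\hbar\big)\le CW^+ .
\]
This proves \eqref{p3}. \qed

\section{Convergence proof}\label{s5}

\subsection{Evolution of the modulated energy}

Since $\delta\le1$, conservation of energy and \eqref{p1} give
\begin{equation}\label{apr}
\frac{\ep^2}n\sum_k\|\nabla_k\Psi(t)\|_2^2+\langle\Lambda\rangle_t\le C .
\end{equation}
Put $\mathfrak h=\V-W$. This is a $C^1$ function of $(t,R)$, bounded together with its first derivatives. Expanding the square in \eqref{W}, we have
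\begin{equation}\label{M2}
\M=\frac1n\langle\Psi,H\Psi\rangle-\int u\cdot j+\Big\langle\frac12\int|u|^2d\nu-\mathfrak h\Big\rangle_t .
\end{equation}
The first term is constant. For the others we use $\partial_t|\Psi|^2+\sum_k\dv_kJ_k=0$ and the momentum identity
\[
\begin{split}
\frac d{dt}\int u\cdot j=\frac1n\sum_k\int\Big(&\partial_tu\cdot J_k+\ep^2\nabla u:\operatorname{Re}(\nabla_k\bar\Psi\otimes\nabla_k\Psi)\\
&+\frac{\ep^2}4\nabla\dv u\cdot\nabla_k|\Psi|^2-n|\Psi|^2u\cdot\nabla_k\V\Big)dR .
\end{split}
\]
Here and below, $u$ and its derivatives are evaluated at $R_k$ in the $k$-th term.

For $\Psi_0\in H^2$ this identity follows by integration by parts. The potential term is justified because $\V\in W^{1,1}_{\rm loc}$ and, for fixed $N$, both $\V$ and $\sum_ku\cdot\nabla_k\V$ are bounded by a multiple of $1+\sum_{k<l}g(R_k-R_l)$. By Hardy's inequality, all terms of the time-integrated identity are continuous in $H^1$. So the identity extends to $\Psi_0\in H^1$.

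We have $\operatorname{Re}(\bar\Psi P_k)=J_k-|\Psi|^2u$ and
\[
\operatorname{Re}(\bar P_k\otimes P_k)=\ep^2\operatorname{Re}(\nabla_k\bar\Psi\otimes\nabla_k\Psi)-u\otimes J_k-J_k\otimes u+|\Psi|^2u\otimes u .
\]
Differentiating \eqref{M2} and substituting these relations, we obtain
\[
\frac{d\M}{dt}=\langle\D W\rangle_t-\frac1n\sum_k\int\Big(\nabla u:\operatorname{Re}(\bar P_k\otimes P_k)+\operatorname{Re}(\bar\Psi P_k)\cdot\xi_k+\frac{\ep^2}4\nabla\dv u\cdot\nabla_k|\Psi|^2\Big)dR,
\]
where
\[
\xi_k=\partial_tu+u\cdot\nabla u+n\nabla_k\mathfrak h=r_2(R_k)-(G+1)\nabla\psi(R_k).
\]
By \eqref{res}, \eqref{psi} and \eqref{p2}, $\frac1n\sum_k|\xi_k|^2\le CW^+$. The last term in $d\M/dt$ is $O(\ep)$ by \eqref{apr}. With \eqref{p3} we conclude that
\[
\frac{d\M}{dt}\le C\Big(\frac1{2n}\sum_k\|P_k\|_2^2+\langle W^+\rangle_t\Big)+C\ep\le C\M+C'\eta .
\]

At $t=0$, replacing $(\nu,j)$ by $(\rho,\rho u)$ in \eqref{M2} costs at most $C\delta$, because the test functions are bounded and Lipschitz and $Y\le C\|\nu-\rho\|_*$. Since $h\rho=e(\rho)+p(\rho)$, what remains is $\frac1n\langle\Psi_0,H\Psi_0\rangle-\mathfrak E$. Thus $\M(0)\le C\delta$. Gronwall's inequality and \eqref{apr} yield
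\begin{equation}\label{fin}
\frac1{2n}\sum_k\|P_k\|_2^2+\langle W^+\rangle_t\le C(\delta+\eta),\qquad0\le t\le T .
\end{equation}
By \eqref{p2}, this proves \eqref{m2} and \eqref{m3}.

Fix a cutoff $0\le\zeta\le1$ equal to $1$ on the support of $\rho$ for all $t$. For $\|w\|_{\Lip}\le1$, since $\nu$ and $\rho$ have mass one,
\[
\Big|\int w\,d(\nu-\rho)\Big|\le\Big|\int w\zeta\,d(\nu-\rho)\Big|+\int\zeta\,d(\rho-\nu)\le C\big(D(\tn-\rho)^{1/2}+\hbar\big).
\]
With \eqref{p2} and \eqref{fin}, this bounds the first term in \eqref{m1}. The bound on the second follows from
\[
\int w\cdot j-\Big\langle\int w\cdot u\,d\nu\Big\rangle_t=\frac1n\sum_k\int w(R_k)\cdot\operatorname{Re}(\bar\Psi P_k)\,dR
\]
and \eqref{fin}.

\subsection{Construction of initial data}

Write $\rho_0,u_0$ for the fluid data, and take a grid of cubes of side $\ell$. Round the numbers $n\int_Q\rho_0$ up or down to integers $k_Q$ with $\sum k_Q=n$. Put
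\[
m_Q=k_Q/n,\qquad\rho_\flat=\sum_Qm_Q\ell^{-3}1_Q .
\]
Then $k_Q\le C\theta^{-3}$, the function $\rho_\flat$ is supported in a fixed ball, and $|\rho_\flat-\rho_0|\le C(\ell+\theta^3)$.

Since $\ell=\hbar/\theta$, there is a fixed $c>0$ such that we can choose $k_Q$ points in each $Q$ at distance at least $4c\hbar$ from one another and from $\partial Q$. Call these points $z_1,\dots,z_n$. Let $\beta$ be a smooth real function supported in the unit ball, with $\|\beta\|_2=1$. Let $\Psi_0$ be the normalized symmetric or antisymmetric product of the functions
\[
(c\hbar)^{-3/2}\beta\Big(\frac{x-z_k}{c\hbar}\Big)e^{iu_0(z_k)\cdot x/\ep}.
\]
Their supports are disjoint, so symmetric local observables have the same expectation as in the plain product. Hence the last two terms in \eqref{delta} are $O(\eta)$. The kinetic energy per nucleus is
\[
\frac1{2n}\sum_k|u_0(z_k)|^2+O(\ep^2/\hbar^2)=\frac12\int\rho_0|u_0|^2+O(\eta+M^{-1}).
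\]

It remains to bound $\V(R)$ on the support of $\Psi_0$. Put $\hat\nu=\nu*\chi_{c\hbar/2}$. This function is bounded by a constant and has mass $m_Q$ in each cube. Let $f$ be the density of the matrix $\bigoplus_Q\gamma_Q$ from Lemma \ref{weyl}(ii). It is also bounded and has the same masses. By \eqref{poin},
\[
D(f-\hat\nu)+D(\rho_\flat-\hat\nu)\le C\ell^2 .
\]
Newton's theorem gives $g*\nu\ge g*\hat\nu$ and, by \eqref{newton}, $\HH(f)\le\lambda^{-2}D(f-\hat\nu)\le C\theta^2$. Therefore (K3) yields
\[
E(R)\le\int e(\rho_\flat)+C\theta\le\int e(\rho_0)+C\eta .
\]
Using \eqref{newton} once more,
\[
n^{-2}\sum_{k<l}g(R_k-R_l)=D(\hat\nu)+O(\hbar^2)=D(\rho_0)+O(\eta).
\]
Since $\frac12\int\rho_0\phi=-GD(\rho_0)$, we conclude that $\frac1n\langle\Psi_0,H\Psi_0\rangle\le\mathfrak E+C(\eta+M^{-1})$. This completes the proof of Theorem \ref{main}. \qed

\section{Discussion}\label{s6}

Theorem \ref{main} answers von Neumann's question for cold dense matter in the Born--Oppenheimer model. The proof never describes the surface layer, which may contain atoms, molecules or a solid crust. It only shows that the error in the stress, wherever it arises, is bounded by the modulated energy and a term of order $\eta$. The physical vacuum condition enters through \eqref{res}: because the enthalpy vanishes linearly, its negative extension absorbs the errors made by nuclei outside the fluid domain.

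We state the limits of the result. First, \eqref{BO} is our starting point, and we do not derive it from the Schr\"odinger equation for electrons and nuclei together. Derivations such as \cite{ST} assume a spectral gap and are not uniform in $N$. The essential use of the ground state is in Step 3 of the proof of Lemma \ref{L1}, where it forces the Fermi surface to be spherical. In the full dynamics this would have to come from collisions, and we have no proof that it does. Second, the theorem is nonrelativistic, it is at zero temperature, and it stops when the fluid solution ceases to be classical. It does not address von Neumann's question for a classical gas governed by the Boltzmann equation. Finally, we do not expect the power $\kappa^{1/8}$ to be sharp, since the first corrections to \eqref{eos} are of order $\kappa$.

\end{document}
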